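\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\n}{\mathfrak n}
\newcommand{\oo}{\mathfrak o}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\nrd}{\mathrm{nrd}}
\renewcommand{\d}{\,{\rm d}}

\begin{document}
\title{Hecke operators and moments of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $L^p$ norms of Hecke eigenforms on a division algebra of prime power degree $n$ by a power of the logarithm of the level and the eigenvalue, for every $p\leq 2n/(n-1)$. In place of a period formula, we majorize the absolute value of the form by its image under a sum of Hecke operators, and approximate this image using the one-dimensional representations. The result is unconditional over function fields. Over number fields it is conditional on the Riemann and Ramanujan conjectures, and a zero-free half-plane alone gives some $p>2$.
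\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be an $L^2$-normalized Hecke eigenform on a compact arithmetic quotient $X$. How unevenly its mass is spread is recorded by the moments
\begin{equation}\label{moments}
\int_X|\phi|^p\d\mu\qquad(p>2).
\end{equation}
For arithmetic surfaces, Iwaniec and Sarnak \cite{IS} conjectured that these grow more slowly than any power of the eigenvalue. On $\GL_2$ the case $p=4$ is tied to $L$-functions by Watson's formula \cite{Wa}. It has received much attention, both under the Lindel\"of or Riemann hypothesis \cite{BK,Zen} and unconditionally \cite{Ki,RW}. On other groups the analogous conjecture can fail for large $p$ \cite{RS}, so the first question is whether it holds for \emph{some} $p>2$.

For $\GL_n$ with $n\geq3$ there is no counterpart of Watson's formula. Marshall \cite{Ma1} determined the local bounds for \eqref{moments}, which are positive powers of the eigenvalue. Amplification saves a small power over local bounds (see \cite{BM,Ma2} for $p=\infty$, and \cite{HH} for surfaces). We know of no subpolynomial bound in the literature for $n\geq 3$ and $p>2$, even under the Riemann hypothesis. In this paper we obtain logarithmic bounds for $p\leq 2n/(n-1)$, simultaneously in the eigenvalue, the weight and the level.

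Let $F$ be a global field with ring of ad\`eles $\A$, and let $D$ be a central division algebra of dimension $n^2\geq4$ over $F$. We assume throughout that
\begin{equation}\label{ram}
\text{$n$ is prime, or $D_{v_0}$ is a division algebra at some non-archimedean place $v_0$.}
\end{equation}
Since $n$ is the least common multiple of the local indices, this is automatic when $n$ is a prime power. Let $G=\mathrm{PGL}_1(D)$, and let $\mu$ be the invariant probability measure on the compact space $X=G(F)\backslash G(\A)$. At a non-archimedean place $v$ we write $\oo_v$, $\varpi_v$ and $q_v$ for the ring of integers, a uniformizer and the size of the residue field. We fix maximal orders $\mathcal O_v\subset D_v$ defining the adelic structure, and identify $\mathcal O_v$ with $M_n(\oo_v)$ where $D$ splits.

A \emph{level} is a finite formal product $\n=\prod v^{e_v}$ of non-archimedean places at which $D$ splits, and its norm is $N=\prod q_v^{e_v}$. Let $K(\n)$ be the image in $G(\A)$ of the group of $k\in\prod_v\mathcal O_v^\times$ such that $k_v\equiv\mathrm{diag}(1,\dots,1,*)\bmod\varpi_v^{e_v}$ for $v\mid\n$. It is contained in the usual group $K_0(\n)$. We fix a basis $(Y_i)$ of the Lie algebra of $G_\infty=\prod_{v\mid\infty}G(F_v)$ and put $\Delta=-\sum Y_i^2$.

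By an \emph{eigenform of level $\n$ and frequency at most $t$}, where $t\geq1$, we mean a $K(\n)$-invariant function $\phi$ with $\|\phi\|_2=1$ which lies in an irreducible subrepresentation of $L^2(X)$ and is a linear combination of eigenfunctions of $\Delta$ with eigenvalues at most $t^2$. For a suitable basis $(Y_i)$ this covers Hecke--Maass forms as well as forms of arbitrary weight. Over a function field $G_\infty$ is trivial and we take $t=1$. We set
$$C:=3Nt,\qquad \LL:=\log C.$$
Implied constants may depend on $D$, on the choices just made, and on $p$ and $\theta$ where these appear. They never depend on $\phi$, $\n$ or $t$.

\begin{theorem}[Moments over function fields]\label{thff}
Let $F$ be a function field, and let $\phi$ be an eigenform of level $\n$. Then
\begin{equation}\label{endpoint}
\int_X|\phi|^{2n/(n-1)}\d\mu\ll\LL^3,
\end{equation}
and uniformly for $V\geq1$,
\begin{equation}\label{tail}
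\int_{|\phi|>V}|\phi|^2\d\mu\ll\LL^2\,V^{-2/(n-1)}.
\end{equation}
\end{theorem}

For a number field $F$ and $\frac12\leq\theta<1$, let $\mathrm H(\theta)$ be the statement that $\zeta_F(s)$, $L(s,\Pi)$ and $L(s,\Pi\times\widetilde\Pi)$ have no zero in $\Re(s)>\theta$, for every cuspidal automorphic representation $\Pi$ of $\GL_n(\A)$ with trivial central character. The Euler products are taken over the non-archimedean places. Thus $\mathrm H(\frac12)$ is the Riemann hypothesis for these functions, in the form of \cite[\S5.7]{IK}. By the Ramanujan conjecture we mean that these $\Pi$ are tempered at all non-archimedean places.

\begin{theorem}[Moments over number fields]\label{thnf}
Let $F$ be a number field, and let $\phi$ be an eigenform of level $\n$ and frequency at most $t$.
\begin{enumerate}
\item[(a)] Under $\mathrm H(\frac12)$ and the Ramanujan conjecture, \eqref{endpoint} and \eqref{tail} hold.
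\item[(b)] Under $\mathrm H(\theta)$ alone, for $2\leq p<2+2(1-\theta)/(n-1)$ we have
$$\|\phi\|_p\ll\LL^{(n-1)/\kappa},\qquad\text{where }\kappa:=1-\theta-(n-1)\big(\tfrac p2-1\big)>0.$$
\end{enumerate}
\end{theorem}

The bound \eqref{tail} rules out concentration on a small set of any shape.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thff} or of Theorem \ref{thnf}(a), we have
$$\|\phi\|_1\gg\LL^{-(n-1)},\qquad \int_E|\phi|^2\d\mu\ll\LL^{2-2/n}\mu(E)^{1/n}$$
for every measurable $E\subset X$. If $F$ is a function field and $\phi$ is invariant under a subgroup of index $I$ in $K(1)$ containing $K(\n)$, then
$$\|\phi\|_\infty\ll I^{\frac12-\frac1{2n}}\LL^{1-\frac1n}.$$
\end{corollary}

\begin{remark}
Let $F=\mathbb Q$, let $D$ split at infinity, and let $\phi$ be a Hecke--Maass form of fixed level whose spectral parameter has size $t$ and points away from the walls. Then \cite[Theorem 1.1]{Ma1} gives
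$$\|\phi\|_{2n/(n-1)}\ll t^{(n-1)/8},\qquad\text{and hence}\qquad\|\phi\|_1\gg t^{-n(n-1)/8}.$$
Under the assumptions of Theorem \ref{thnf}(a), both powers of $t$ become powers of $\log t$, and the condition on the spectral parameter disappears. Hecke operators were used to bound the mass of small sets by Bourgain and Lindenstrauss \cite{BoL}, and for division algebras of prime degree by Silberman and Venkatesh \cite{SV}. Their results are unconditional, and concern tubes around pieces of orbits of subgroups rather than arbitrary sets. Over a function field, the finite sets $X/K(\n)$ are the vertex sets of Ramanujan complexes of the kind constructed in \cite{LSV}. Corollary \ref{cor} shows that a set carrying half of the mass of a Hecke eigenvector has measure $\gg\LL^{2-2n}$. This may be compared with the theorem of Brooks and Lindenstrauss \cite{BrL}, in which such a set, for an arbitrary eigenvector of a regular graph with few short cycles, is shown to contain a small power of the number of vertices.
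\end{remark}

These results come from two general inequalities. Let $M$ be a compact Riemannian manifold, possibly disconnected or of dimension zero, with a probability measure $\mu$ proportional to the volume on each component. For a non-zero Lipschitz function $f$ we put
$$\ell(f):=\log\big(C+\|\nabla f\|_2/\|f\|_2\big).$$
Let $\phi$ be a Lipschitz function with $\|\phi\|_2=1$, and let $\TT$ be a bounded self-adjoint operator on $L^2(M)$. The next two hypotheses involve parameters $B$, $h$ and $\eta$. In the main application $\TT$ is a sum of Hecke operators at places of norm about $P$, and these parameters are of size $P^{(n-1)/2}$, $1$ and $P^{-1/2}$.

\begin{hypothesis}[Majorization]\label{hypmaj}
The operator $\TT$ preserves non-negativity, $\TT1$ is a constant $B$, and $|\phi|\leq\TT|\phi|$.
\end{hypothesis}

\begin{hypothesis}[Approximation]\label{hypapp}
There is an orthogonal projection $f\mapsto f^\sharp$ commuting with $\TT$ such that, with $f^\flat:=f-f^\sharp$, every non-zero Lipschitz function $f$ satisfies
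$$\|f^\sharp\|_\infty\leq h\|f\|_1,\qquad\langle\TT f^\flat,f^\flat\rangle\leq\eta\,\ell(f)\|f\|_2^2.$$
\end{hypothesis}

\begin{theorem}\label{thtail}
Suppose that Hypotheses \ref{hypmaj} and \ref{hypapp} hold, the latter in the stronger form
\begin{equation}\label{strong}
\|\TT f^\flat\|_2\leq\eta\,\ell(f)\|f\|_2.
\end{equation}
Then
$$\int_{|\phi|>2hB}|\phi|^2\d\mu\leq4\eta^2\ell(|\phi|)^2.$$
\end{theorem}

\begin{theorem}\label{thmoment}
Suppose that Hypotheses \ref{hypmaj} and \ref{hypapp} hold. If $2\leq p\leq4$ and
$$\eta B^{p/2-1}\ell\big(|\phi|^{p/2}\big)\leq\tfrac12,$$
then $\int_M|\phi|^p\d\mu\leq2hB^{p/2}$.
\end{theorem}

\begin{remark}
\
\begin{enumerate}
\item The pointwise inequality behind Hypothesis \ref{hypmaj} is also the starting point of \cite{BoL,SV}. In place of their Diophantine analysis, we expand the function $|\phi|$ spectrally. This is why the $L$-functions of all forms of the given level intervene, and not only those of $\phi$.
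\item The Riemann hypothesis enters as a spectral gap for a sum of operators over many primes. It is used in this way for class groups by Jao, Miller and Venkatesan \cite{JMV}.
\item The proof of Theorem \ref{thmoment} is modelled on a step of Moser's iteration. It needs only an upper bound on the spectrum of $\TT$, which allows us to avoid the Ramanujan conjecture in Theorem \ref{thnf}(b).
\item We prove nothing unconditional over number fields, and we do not claim that the exponent $2n/(n-1)$ is optimal.
\end{enumerate}
\end{remark}

\section{General moment bounds}

We begin with the two general inequalities. Since $\TT$ preserves non-negativity and $\TT1=B$, we have
\begin{equation}\label{main}
\|\TT f^\sharp\|_\infty\leq B\|f^\sharp\|_\infty\leq hB\|f\|_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thtail}]
Take $f=|\phi|$, so that $\|f\|_1\leq\|f\|_2=1$. By Hypothesis \ref{hypmaj} and \eqref{main},
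$$f\leq\TT f\leq hB+|\TT f^\flat|.$$
Hence $f\leq2|\TT f^\flat|$ wherever $f>2hB$. We square, integrate and apply \eqref{strong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmoment}]
Take $f=|\phi|^{p/2}$. This is a Lipschitz function, and $\|f\|_1\leq1$ because $p\leq4$. Jensen's inequality for the averaging operator $\TT/B$ gives
$$f\leq(\TT|\phi|)^{p/2}\leq B^{p/2-1}\TT f.$$
We multiply by $f$ and integrate. As $\TT f^\flat$ is orthogonal to $f^\sharp$, we find that
$$\|f\|_2^2\leq B^{p/2-1}\big(\langle\TT f^\sharp,f\rangle+\langle\TT f^\flat,f^\flat\rangle\big)
\leq hB^{p/2}+\eta B^{p/2-1}\ell(f)\|f\|_2^2.$$
The last term is at most $\frac12\|f\|_2^2$, and $\|f\|_2^2=\int|\phi|^p\d\mu$.
\end{proof}

\section{Division algebras}

In this section we describe the spectrum of $M:=X/K(\n)$. Over a function field $M$ is finite. Over a number field it is a finite union of compact quotients $\Gamma\backslash G_\infty$. We give it the left-invariant metric for which the $Y_i$ are orthonormal, so that its Laplacian is $\Delta$.

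Let $\Xi$ be the set of functions on $M$ of the form $\chi\circ\nrd$, where $\chi$ is an id\`ele class character with $\chi^n=1$ and $\nrd$ is the reduced norm. The reduced norm maps the group defining $K(\n)$ onto $\prod_v\oo_v^\times$. Therefore each such $\chi$ is unramified at all non-archimedean places, and $h:=|\Xi|\ll1$. The elements of $\Xi$ are orthonormal, and our approximation is
\begin{equation}\label{sharp}
f^\sharp:=\sum_{\xi\in\Xi}\langle f,\xi\rangle\xi.
\end{equation}
It satisfies $\|f^\sharp\|_\infty\leq h\|f\|_1$, and it commutes with the Hecke operators. The rest of the spectrum is described by the following proposition. Over a function field, the analytic conductor means the norm of the conductor.

\begin{proposition}\label{proptransfer}
Let $\sigma$ be an irreducible subrepresentation of $L^2(X)$ which is not spanned by an element of $\Xi$. Suppose that $\sigma$ contains a non-zero $K(\n)$-invariant eigenfunction of $\Delta$ with eigenvalue $\lambda$. Then there is a cuspidal automorphic representation $\Pi$ of $\GL_n(\A)$ with trivial central character such that $\Pi_v\simeq\sigma_v$ wherever $D$ splits. Moreover, the analytic conductors of $L(s,\Pi)$ and $L(s,\Pi\times\widetilde\Pi)$ are at most $(C+\lambda)^{O(1)}$.
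\end{proposition}

The proof uses a crude elliptic estimate, which will also be needed later.

\begin{lemma}\label{lemelliptic}
Let $f\in L^2(M)$ be a linear combination of eigenfunctions of $\Delta$ with eigenvalues at most $\lambda$, and let $Z$ be a fixed element of the enveloping algebra of $G_\infty$. Then
$$\|Zf\|_2\ll(2+\lambda)^{O(1)}\|f\|_2,\qquad\|f\|_\infty\ll(C+\lambda)^{O(1)}\|f\|_2.$$
\end{lemma}

\begin{proof}
Fix a compact neighbourhood $\Omega$ of the identity in $G_\infty$. Interior elliptic regularity and Sobolev's inequality give an integer $J=J(Z)$ such that
$$|Zf(x)|^2\ll\sum_{0\leq j\leq J}\int_\Omega|\Delta^jf(xg)|^2\d g\qquad(x\in X).$$
Integration over $x$ proves the first bound. Since $X$ is compact and $G(F)$ is discrete, the fibres of the map $y\mapsto xy$ from $\Omega K(1)$ to $X$ have bounded cardinality. Hence, for any open subgroup $K$ of $K(1)$ and any continuous $K$-invariant function $u$,
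\begin{equation}\label{local}
\int_\Omega|u(xg)|^2\d g\ll[K(1):K]\,\|u\|_2^2.
\end{equation}
The second bound follows on taking $Z=1$, because $[K(1):K(\n)]\leq N^{n^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proptransfer}]
We use the global Jacquet--Langlands correspondence, proved in \cite{Ba,BRe} for number fields and in \cite{BRo} for function fields. It attaches to $\sigma$ a representation $\Pi$ in the discrete spectrum of $\GL_n(\A)$, with trivial central character. At split places $\Pi_v\simeq\sigma_v$. At the other places the characters of $\Pi_v$ and $\sigma_v$ agree up to sign on corresponding regular elements. The same papers prove multiplicity one and strong multiplicity one for $D^\times$.

We first consider a non-archimedean place $v$ at which $D$ does not split. Write $D_v=M_r(E_v)$ with $E_v$ a division algebra. Since $\sigma_v$ has a vector fixed by $\mathcal O_v^\times$, its cuspidal support consists of unramified characters of $E_v^\times$. Expand $\Pi_v$ in the Grothendieck group as a combination of standard modules, all of which have the cuspidal support of $\Pi_v$. The local transfer sends each standard module to zero or, up to sign, to a standard module, and it is injective on those which survive. So one of them transfers to a standard module with the cuspidal support of $\sigma_v$. The latter is induced from unramified twists of Steinberg representations, and hence so is the former. We draw two conclusions. First, the cuspidal support of $\Pi_v$ consists of unramified characters, so $\Pi_v$ has a vector fixed by an Iwahori subgroup. Second, if $r=1$, this cuspidal support is a single segment
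\begin{equation}\label{segment}
\{\chi,\chi\nu,\dots,\chi\nu^{n-1}\},\qquad\nu=|\cdot|_v.
\end{equation}

Next we show that $\Pi$ is cuspidal; a place $v_0$ as in \eqref{ram} serves the same purpose in \cite{LSV}. By \cite{MW}, there are a factorization $n=km$ and a unitary cuspidal representation $\tau$ of $\GL_k(\A)$ such that $\Pi$ is a constituent of
$$\tau|\det|^{(m-1)/2}\times\tau|\det|^{(m-3)/2}\times\dots\times\tau|\det|^{-(m-1)/2}.$$
If $k=1$, then strong multiplicity one gives $\sigma=\tau\circ\nrd$, which has been excluded. Suppose that $k,m\geq2$. Then $n$ is composite, so \eqref{segment} holds at $v_0$. The cuspidal support of $\tau_{v_0}$ therefore consists of unramified characters, with real exponents $x_1\leq\dots\leq x_k$, say. The $n$ numbers $x_i+j$ with $0\leq j<m$ form a progression of difference $1$, which forces $x_{i+1}-x_i=m$. No two of the $x_i$ differ by $1$, so the corresponding principal series is irreducible \cite{Zel} and equal to $\tau_{v_0}$. But $\tau_{v_0}$ is unitary and generic, so $|x_i|<\frac12$ by \cite{JS}. This contradicts $x_2-x_1=m$. Hence $m=1$.

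We turn to the conductors. Suppose that $\Pi_v$ has a vector fixed by $1+\varpi_v^eM_n(\oo_v)$, with $e\geq1$. We claim that its conductor exponent $f_v$ is at most $ne$. Apply the local functional equation of \cite{GJ}, with an unramified additive character, to the indicator function of this group and to a bi-invariant matrix coefficient equal to $1$ at the identity. The zeta integral is a non-zero constant, and the Fourier transform is supported in $\varpi_v^{-e}M_n(\oo_v)$. Thus $\gamma(s,\Pi_v)$ is a Laurent series in $q_v^s$ in which every exponent is at least $-ne$. On the other hand, $\gamma(s,\Pi_v)$ is a non-zero multiple of
$$q_v^{-f_vs}L(1-s,\widetilde\Pi_v)/L(s,\Pi_v),$$
whose lowest exponent is at most $-f_v$. The claim follows. We apply it with $e=e_v$ for $v\mid\n$, and with $e=1$ where $D$ does not split. The conductor of $\Pi$ is therefore $\ll N^n$. By \cite{BH}, the conductor exponent of $\Pi_v\times\widetilde\Pi_v$ is at most $2nf_v$.

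Finally, we apply Lemma \ref{lemelliptic} to a finite set of generators of the centre of the enveloping algebra. It shows that at each archimedean place the infinitesimal character of $\sigma_v$, which is also that of $\Pi_v$, has size at most $(2+\lambda)^{O(1)}$. The same bound then holds for the shifts in the gamma factors of both $L$-functions.
\end{proof}

\section{Sums of Hecke operators}

We now construct operators which satisfy Hypotheses \ref{hypmaj} and \ref{hypapp}. We treat two cases together.
\begin{itemize}
\item In the \emph{tempered case}, either $F$ is a function field or the assumptions of Theorem \ref{thnf}(a) hold. We then put $\delta=\frac12$.
\item In the \emph{half-plane case}, $F$ is a number field and $\mathrm H(\theta)$ holds. We then put $\delta=1-\theta$.
\end{itemize}
Over a function field we rely on Lafforgue's theorem \cite[Th\'eor\`eme VI.10]{La}. It states that cuspidal representations of general linear groups with central character of finite order are tempered at every place, and that the zeros of their Rankin--Selberg $L$-functions (in particular, of their standard $L$-functions) lie on $\Re(s)=\frac12$.

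From now on $v$ denotes a non-archimedean place. Let $S$ be the set of those $v$ which divide $\n$ or at which $D$ does not split. For $v\notin S$, define
$$T_vf(x):=q_v^{-(n-1)/2}\sum_gf(xg),$$
where $g$ runs over representatives of the $d_v=(q_v^n-1)/(q_v-1)$ cosets $g\,\GL_n(\oo_v)$ in the double coset of $\mathrm{diag}(\varpi_v,1,\dots,1)$. The adjoint $T_v^*$ is given by the same formula with the inverse double coset. Among the $d_v^2$ terms of $T_v^*T_vf(x)$, at least $d_v$ are equal to $q_v^{1-n}f(x)$. Consequently the self-adjoint operator
$$R_v:=T_v^*T_v-\gamma_v,\qquad\gamma_v:=d_vq_v^{1-n}\in[1,2],$$
preserves non-negativity, as do $T_v$ and $T_v^*$.

Fix a smooth function $w\geq0$ supported in $[\frac23,\frac32]$, with $w(1)=1$, and write
$$w_P(v^k):=\frac{\log q_v}{P}\,w\Big(\frac{q_v^k}P\Big).$$
Over a number field, every real $P\geq2$ is called \emph{admissible}. Over a function field with field of constants $\mathbb F_q$, the admissible values are $P=q^{nj}$ with $j\geq1$, and $w_P(v^k)$ then vanishes unless $q_v^k=P$. Chebyshev's bound and the estimate $\sum_{v\in S}\log q_v\ll\LL$ give
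\begin{equation}\label{cheb}
\sum_vw_P(v)\ll1,\qquad\sum_v\sum_{k\geq2}w_P(v^k)\ll P^{-1/2},\qquad\sum_{v\in S}\sum_{k\geq1}w_P(v^k)\ll\frac\LL P.
\end{equation}
Our operators are
$$\TT_P:=\sum_{v\notin S}w_P(v)(T_v+T_v^*),\qquad\RR_P:=\sum_{v\notin S}w_P(v)R_v.$$
They are self-adjoint and preserve non-negativity. They send the function $1$ to constants, and by \eqref{cheb},
\begin{equation}\label{degree}
\TT_P1\ll P^{(n-1)/2},\qquad\RR_P1\ll P^{n-1}.
\end{equation}

\begin{proposition}\label{propapp}
Let $P$ be admissible, let $f$ be a non-zero Lipschitz function on $M$, and define $f^\flat=f-f^\sharp$ by \eqref{sharp}. In the tempered case,
$$\|\TT_Pf^\flat\|_2\ll P^{-1/2}\ell(f)\|f\|_2.$$
In the half-plane case there is a constant $c>0$ such that
$$\langle\TT_Pf^\flat,f^\flat\rangle\leq cP^{-\delta/2}\ell(f)\|f\|_2^2,\qquad
\langle\RR_Pf^\flat,f^\flat\rangle\leq cP^{-\delta}\ell(f)\|f\|_2^2.$$
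\end{proposition}

\begin{proposition}\label{propmaj}
There is a constant $c>0$ with the following property. Let $\phi$ be an eigenform of level $\n$ and frequency at most $t$ which is not a multiple of an element of $\Xi$, and let $P\geq c\LL^2$ be admissible. In the tempered case, $|\phi|\leq c\TT_P|\phi|$. In the half-plane case, at least one of the inequalities
$$|\phi|\leq c\TT_P|\phi|,\qquad|\phi|\leq c\RR_P|\phi|$$
holds on the whole of $M$.
\end{proposition}

Both propositions rest on an estimate for sums over prime powers. For $\Pi$ as in Proposition \ref{proptransfer}, write
$$-\frac{L'}L(s,\Pi)=\sum_v\sum_{k\geq1}\frac{a_\Pi(v^k)\log q_v}{q_v^{ks}},\qquad
-\frac{L'}L(s,\Pi\times\widetilde\Pi)=\sum_v\sum_{k\geq1}\frac{b_\Pi(v^k)\log q_v}{q_v^{ks}}.$$
For $v\notin S$ we have $b_\Pi(v^k)=|a_\Pi(v^k)|^2$, and $T_v$ acts on the $K(\n)$-invariant vectors of $\sigma$ by the scalar $a_\Pi(v)$. In the tempered case,
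\begin{equation}\label{tempered}
|a_\Pi(v^k)|\leq n,\qquad|b_\Pi(v^k)|\leq n^2
\end{equation}
for every $v$. Over a number field we have unconditionally, for every $v$ (see \cite{JS} and \cite[Lemma a]{HR}),
\begin{equation}\label{uncond}
|a_\Pi(v^k)|\leq nq_v^{k/2},\qquad b_\Pi(v^k)\geq0.
\end{equation}

\begin{lemma}\label{lemexplicit}
Let $\Pi$ and $\lambda$ be as in Proposition \ref{proptransfer}, and let $P$ be admissible. In both cases,
\begin{align}
\sum_{v,k}w_P(v^k)a_\Pi(v^k)&\ll P^{-\delta}\log(C+\lambda),\label{suma}\\
\sum_{v,k}w_P(v^k)b_\Pi(v^k)&=\beta_\Pi+O\big(P^{-\delta}\log(C+\lambda)\big).\label{sumb}
\end{align}
Here $\beta_\Pi=\int_0^\infty w$ over a number field, and $\beta_\Pi\geq\log q$ over a function field. In the half-plane case we also have
\begin{equation}\label{sum1}
\sum_{v\notin S}w_P(v)=\int_0^\infty w+O\big(P^{-\delta}+\LL/P\big).
\end{equation}
\end{lemma}

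\begin{proof}
Let $F$ be a number field, and let $\widetilde w$ be the Mellin transform of $w$. We apply the explicit formula \cite[\S5.5]{IK}. The function $L(s,\Pi)$ is entire. The only pole of $L(s,\Pi\times\widetilde\Pi)$ in $\Re(s)>0$ is a simple pole at $s=1$, and it contributes $\widetilde w(1)=\int w$. Each zero $\rho$ contributes $-\widetilde w(\rho)P^{\rho-1}$, where $\Re(\rho)\leq1-\delta$. By \cite[Proposition 5.7]{IK} and Proposition \ref{proptransfer}, the number of zeros with $\Re(\rho)\geq-\frac12$ and $|\Im(\rho)-y|\leq1$ is $\ll\log(C+\lambda+|y|)$. Since $\widetilde w$ decays rapidly in vertical strips, these zeros contribute $O(P^{-\delta}\log(C+\lambda))$. The remaining terms are $O(P^{-1}\log(C+\lambda))$. This proves \eqref{suma} and \eqref{sumb}. The same argument for $\zeta_F$, together with \eqref{cheb}, gives \eqref{sum1}.

Now let $F$ be a function field, and write $P=q^m$ with $n\mid m$. Each of the two $L$-functions has the form
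$$\prod_\omega(1-\omega q^{-s})\Big/\prod_{\omega'}(1-\omega'q^{-s}),$$
and the corresponding sum over $v$ and $k$ equals
$$\frac{\log q}P\Big(\sum_{\omega'}\omega'^m-\sum_\omega\omega^m\Big).$$
For $L(s,\Pi)$ there is no $\omega'$. For $L(s,\Pi\times\widetilde\Pi)$ the $\omega'$ are the numbers $\zeta$ and $q\zeta$, where $\zeta$ runs over the solutions of $\Pi\otimes\zeta^{\deg\det}\simeq\Pi$ (see \cite[Appendice B]{La}). Comparing central characters gives $\zeta^n=1$, and so $\zeta^m=1$. By the functional equation and Proposition \ref{proptransfer}, the number of $\omega$ is $O(\LL)$. By Lafforgue's theorem, $|\omega|=q^{1/2}$. This proves \eqref{suma} and \eqref{sumb}, with $\beta_\Pi$ equal to $\log q$ times the number of $\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propapp}]
The orthogonal complement of $\Xi$ in $L^2(M)$ has an orthonormal basis $(u_j)$ of eigenfunctions of $\Delta$, each of which lies in an irreducible subrepresentation of $L^2(X)$. Let $\lambda_j$ be the eigenvalue of $u_j$, let $\Pi_j$ be given by Proposition \ref{proptransfer}, and put $L_j=\log(C+\lambda_j)$. Then $\TT_Pu_j=t_ju_j$ and $\RR_Pu_j=r_ju_j$, where
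$$t_j=2\Re\sum_{v\notin S}w_P(v)a_{\Pi_j}(v),\qquad r_j=\sum_{v\notin S}w_P(v)\big(b_{\Pi_j}(v)-\gamma_v\big).$$

In the tempered case, \eqref{cheb} and \eqref{tempered} allow us to remove from \eqref{suma} the terms with $k\geq2$ or $v\in S$. This gives
\begin{equation}\label{tj1}
t_j\ll P^{-1/2}L_j.
\end{equation}
In the half-plane case, the terms of \eqref{suma} with $v\in S$ contribute $O(P^{-1/2}\LL)$, by \eqref{cheb} and \eqref{uncond}. By the Cauchy--Schwarz inequality, \eqref{uncond} and \eqref{sumb}, those with $v\notin S$ and $k\geq2$ contribute at most
$$\Big(\sum_{v,k}w_P(v^k)b_{\Pi_j}(v^k)\Big)^{1/2}\Big(\sum_v\sum_{k\geq2}w_P(v^k)\Big)^{1/2}\ll P^{-1/4}L_j.$$
To bound $r_j$ from above, we add the non-negative terms of \eqref{sumb} with $k\geq2$ or $v\in S$, and then use $\gamma_v\geq1$ and \eqref{sum1}. The two main terms cancel. Since $\delta\leq\frac12$, we arrive at
\begin{equation}\label{tj2}
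t_j\ll P^{-\delta/2}L_j,\qquad\max(r_j,0)\ll P^{-\delta}L_j.
\end{equation}

It remains to average $L_j$ over the spectrum of $f$. Put $f_j=\langle f,u_j\rangle$ and $Q=e^{\ell(f)}$. Since $Q\geq C$ and $\log(1+y)\leq\sqrt y$ for $y\geq0$, we have
$$L_j\leq\log(Q^2+\lambda_j)\leq2\ell(f)+\sqrt{\lambda_j}/Q.$$
Moreover $\sum_j\lambda_j|f_j|^2\leq\|\nabla f\|_2^2\leq Q^2\|f\|_2^2$, and $\ell(f)\geq1$. Therefore
$$\sum_jL_j^2|f_j|^2\leq9\,\ell(f)^2\|f\|_2^2,\qquad\sum_jL_j|f_j|^2\leq3\,\ell(f)\|f\|_2^2,$$
the second bound following from the first by the Cauchy--Schwarz inequality. We combine the first with \eqref{tj1} and the second with \eqref{tj2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmaj}]
We apply Proposition \ref{proptransfer} to the representation containing $\phi$, with some $\lambda\leq t^2$, so that $\log(C+\lambda)\ll\LL$. For $v\notin S$ we have, at every point of $M$,
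\begin{equation}\label{pointwise}
|a_\Pi(v)|\,|\phi|=|T_v\phi|\leq T_v|\phi|,\qquad
\big||a_\Pi(v)|^2-\gamma_v\big|\,|\phi|=|R_v\phi|\leq R_v|\phi|.
\end{equation}

In the tempered case, \eqref{tempered}, \eqref{sumb} and \eqref{cheb} give
$$\sum_{v\notin S}w_P(v)|a_\Pi(v)|\geq\frac1n\sum_{v\notin S}w_P(v)b_\Pi(v)=\frac{\beta_\Pi}n+O(P^{-1/2}\LL)\gg1,$$
provided that $c$ is large enough. Summing the first inequality of \eqref{pointwise} with the weights $w_P(v)$, we get $|\phi|\ll\TT_P|\phi|$.

In the half-plane case we use a variant of the dichotomy in the amplifier of \cite{IS}. For each $v\notin S$, either $|a_\Pi(v)|\geq\frac12$ or $\gamma_v-|a_\Pi(v)|^2\geq\frac34$. By \eqref{sum1}, one of these two sets of places has total weight $\gg1$. We sum the corresponding inequality of \eqref{pointwise} over that set. The remaining terms of $\TT_P|\phi|$ or $\RR_P|\phi|$ are non-negative, and the result follows.
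\end{proof}

\section{Moments of Hecke eigenforms}

We can now apply Theorems \ref{thtail} and \ref{thmoment} on $M=X/K(\n)$. If $\phi$ is a multiple of an element of $\Xi$, then $|\phi|=1$ and there is nothing to prove, so we exclude this case. We have $\|\nabla\phi\|_2\leq t$, and Lemma \ref{lemelliptic} gives
\begin{equation}\label{crude}
\|\phi\|_\infty\leq C^{O(1)}.
\end{equation}
For $2\leq p\leq4$, the function $f=|\phi|^{p/2}$ satisfies $\|f\|_2\geq1$ and $\|\nabla f\|_2\leq2\|\phi\|_\infty t$. Hence
\begin{equation}\label{ell}
\ell\big(|\phi|^{p/2}\big)\ll\LL\qquad(2\leq p\leq4).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thff} and \ref{thnf}(a)]
We are in the tempered case. Let $c$ be as in Proposition \ref{propmaj}, and let $P\geq c\LL^2$ be admissible. By that proposition and \eqref{degree}, the operator $\TT=c\TT_P$ satisfies Hypothesis \ref{hypmaj} with $B\ll P^{(n-1)/2}$. By Proposition \ref{propapp}, it satisfies Hypothesis \ref{hypapp} and \eqref{strong} with $h\ll1$ and $\eta\ll P^{-1/2}$. Write
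$$m(V):=\int_{|\phi|>V}|\phi|^2\d\mu.$$
Theorem \ref{thtail} and \eqref{ell} show that, for some constant $c'>0$,
$$m\big(c'P^{(n-1)/2}\big)\ll\LL^2/P.$$
If $V$ exceeds a sufficiently large multiple of $\LL^{n-1}$, we choose the largest admissible $P$ with $c'P^{(n-1)/2}\leq V$. Then $P\asymp V^{2/(n-1)}$ and $P\geq c\LL^2$, so \eqref{tail} follows. For the remaining $V$, the bound \eqref{tail} is a consequence of $m(V)\leq1$.

Finally, for $p=2n/(n-1)$ we have $p-2=2/(n-1)$. By \eqref{tail} and \eqref{crude},
$$\int_X|\phi|^p\d\mu=(p-2)\int_0^{\|\phi\|_\infty}V^{p-3}m(V)\d V\ll1+\LL^2\int_1^{\|\phi\|_\infty}\frac{\d V}V\ll\LL^3.$$
This is \eqref{endpoint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thnf}(b)]
We are in the half-plane case, and $2\leq p<3$. Let $P\geq c\LL^2$. By \eqref{degree} and Propositions \ref{propapp} and \ref{propmaj}, at least one of the operators $c\TT_P$ and $c\RR_P$ satisfies Hypotheses \ref{hypmaj} and \ref{hypapp}. We have $h\ll1$ and, respectively,
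$$B\ll P^{(n-1)/2},\quad\eta\ll P^{-\delta/2}\qquad\text{or}\qquad B\ll P^{n-1},\quad\eta\ll P^{-\delta}.$$
In either event \eqref{ell} gives
$$\eta B^{p/2-1}\ell\big(|\phi|^{p/2}\big)\ll P^{-\kappa/2}\LL.$$
We take $P$ to be a large constant multiple of $\LL^{2/\kappa}$, which is permitted because $\kappa\leq\frac12$. The left-hand side is then at most $\frac12$, and Theorem \ref{thmoment} yields
$$\|\phi\|_p\ll B^{1/2}\ll P^{(n-1)/2}\ll\LL^{(n-1)/\kappa}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{tail} there is a $V\ll\LL^{n-1}$ such that $m(V)\leq\frac12$. Then
$$\tfrac12\leq\int_{|\phi|\leq V}|\phi|^2\d\mu\leq V\|\phi\|_1,$$
which is the first bound. For the second we may assume that $\mu(E)>0$. We use
$$\int_E|\phi|^2\d\mu\leq V^2\mu(E)+m(V)$$
and \eqref{tail}, with $V$ defined by $V^{2n/(n-1)}=\LL^2/\mu(E)$.

Finally, let $F$ be a function field, and let $K$ be the subgroup of index $I$ in the statement. We take $E=xK$, on which $\phi$ is constant. Applying \eqref{local} to the indicator function of $E$ gives $\mu(E)\gg1/I$. Hence
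$$|\phi(x)|^2\ll\LL^{2-2/n}\mu(E)^{1/n-1}\ll\LL^{2-2/n}I^{1-1/n}.\qedhere$$
\end{proof}

\end{document}
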